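# Normal integral models of Shimura varieties with Γ₁(p)-level are Cohen–Macaulay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that normal, tamely ramified covers of parahoric local models are splinters, hence Cohen–Macaulay and pseudo-rational. This holds for all reductive groups if $p\ge5$, and for tamely ramified groups for every $p$. In particular, the normalized $\Gamma_1(p)$-models are Cohen–Macaulay for every unitary signature, and Gorenstein in the Siegel case. We count the points in their fibres over the Iwahori model. We also determine exactly where the Haines–Stroh model is flat, normal or Cohen–Macaulay. Its flat closure is never normal in genus at least two, which answers a question of Marazza.

## 1. Introduction

### Previous results

Oort–Tate generators define integral models with $\Gamma_1(p)$-level that are finite over the Iwahori models. We write $\mathcal A^{GL}$ for the unitary model of Haines–Rapoport and Shadrach, indexed by $0<r<n$ as in [Ma, §3.1]. We write $\mathcal A^{HS}$ for the Haines–Stroh model for $\mathrm{GSp}_{2n}$. Marazza [Ma] proved the following.

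- $\mathcal A^{GL}$ is not normal unless $r=n-1$. For $r=1$, its normalization is described by a Veronese ring.
- For $n\ge2$, $\mathcal A^{HS}$ is topologically flat but not flat.

He asked whether the flat closure of $\mathcal A^{HS}$ is normal, and reported computer evidence against this for $\mathrm{GSp}_4$.

Pappas and Rapoport [PR2] have since proposed toric $\Gamma_1(p)$-models for general groups, and constructed them in many PEL cases. They expect these models to be rarely normal, and their computations suggest that the flat closure can also fail to be normal. They avoid the normalization because "there seems no systematic way of analyzing the local structure of the normalization".

At parahoric level, local models are known to be Cohen–Macaulay [He, HR, FHLR, HSY]. At Iwahori level they are Gorenstein for unramified groups, by work of He and Brion–Polo (see [Pe, §1.2]). Their pseudo-rationality is conjectured in [FHLR, Conj. 5.20] and [AGLR, Conj. 7.28]. It is proved in [FHLR] at special level and in equal characteristic.

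### New results

Let $G$ be a connected reductive group over a $p$-adic field, $\mu$ a conjugacy class of geometric cocharacters, and $\mathcal G$ a parahoric model. We assume that $G_{\rm ad}$ is a product of Weil restrictions of tamely ramified groups. **This is automatic for $p\ge5$.**

Let $O$ be the ring of integers of the completed maximal unramified extension of the reflex field, with uniformizer $\varpi$ and residue field $k=\overline{\mathbb F}_p$. Let $M_{\mathcal G}$ be the local model over $O$, as in [FHLR]. A Noetherian domain is a *splinter* if it is a direct summand, as a module, of every finite extension domain.

**Theorem A.** *Let $R$ be the completed local ring of $M_{\mathcal G}$ at a closed point of the special fibre.*

1. *Let $t\in[0,1)$ be rational, and let $S\supset R$ be a finite extension domain containing an element $\varpi^t$. There is an $R$-linear map $S\to R$ sending $\varpi^t$ to $1$.*
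2. *Let $R'\supset R$ be a finite normal extension domain. Suppose it is tamely ramified at the height one primes containing $\varpi$, and unramified at the other height one primes. Then $R'$ is a splinter. In particular it is Cohen–Macaulay and pseudo-rational.*
3. *If $\mathcal G$ is an Iwahori, then $R$ is Gorenstein, and $R'$ is Gorenstein if and only if $\sqrt{\varpi R'}$ is principal.*

**Corollary.**

(a) *$M_{\mathcal G}$ is pseudo-rational. Thus the conjecture above holds for $p\ge5$.*

(b) *Let $\mathcal S$ be an integral model over $O$ of a Shimura variety with parahoric level $K_p$, whose completed local rings are those of $M_{\mathcal G}$, as for the models of [KPZ]. Let $K'_p\subset K_p$ be open and normal of index prime to $p$. Then the normalization of $\mathcal S$ in the Shimura variety of level $K'_p$ is Cohen–Macaulay and pseudo-rational.*

Part (b) covers $\Gamma_1(p)$ and all the $\Gamma_1(p)$-type levels of [PR2].

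For Marazza's models we prove more. Here $p$ is odd, $N=p-1$, and we work over $O=W(k)$. Put $h=n$ in the unitary case, and $(h,r)=(2n,n)$ in the Siegel case. Write $(i,j]=\{i+1,\dots,j\}$, read modulo $h$.

The Kottwitz–Rapoport strata of the Iwahori model are indexed by *necklaces*. These are sequences $T=(T_i)_{i\in\mathbb Z/h}$ of $r$-element subsets of $\mathbb Z/h$ with
$$T_{i-1}\setminus\{i\}\subset T_i .$$
The $T_i$ are the supports of the difference vectors of [Ma]. In the Siegel case one also requires $T_{-i}=T_i^\perp$, where $a^*=1-a$ and $I^\perp=\{a:a^*\notin I\}$. Put
$$\nu(T)=\#\{T_0,\dots,T_n\},\qquad f(T)=\#\{1\le i\le n:T_{i-1}=T_i\}.$$
In the unitary case, let $g(T)$ be the greatest common divisor of $N$ and the numbers $|(i,j]\setminus T_i|$ for $0\le i<j\le n$ with $T_i=T_j$. It divides $\gcd(N,n-r)$, with equality on the minimal stratum $T_i=(i,i+r]$.

**Theorem B.** *The normalizations of $\mathcal A^{GL}$ and $\mathcal A^{HS}$ are Cohen–Macaulay and pseudo-rational. Let $x$ be a closed point of the Iwahori model in the stratum $T$.*

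1. *The normalization of $\mathcal A^{HS}$ is Gorenstein. It has $N^{n+1-\nu(T)}$ points over $x$.*
2. *The normalization of $\mathcal A^{GL}$ has $g(T)N^{n-\nu(T)}$ points over $x$. It is Gorenstein at these points if and only if $g(T)=1$.*

**Theorem C.** *Let $z$ be a closed point of $\mathcal A^{HS}$ over the stratum $T$. Then $\mathcal A^{HS}$ has $N^{n+1-\nu(T)-f(T)}$ branches at $z$, and the following are equivalent:*

1. *$\mathcal A^{HS}$ is flat over $O$ at $z$;*
2. *$\mathcal A^{HS}$ is normal at $z$;*
3. *$\mathcal A^{HS}$ is Cohen–Macaulay at $z$;*
4. *its flat closure is normal at $z$;*
5. *its flat closure is Cohen–Macaulay at $z$;*
6. *$T_i=T_i^\perp$ for all $i$.*

*Exactly $3^n$ strata satisfy (6). For every $n\ge2$ and every odd $p$, the flat closure is neither normal, nor Cohen–Macaulay, nor geometrically unibranch.*

The lifting argument in §4 adapts the inversion of adjunction of [MSTWW] and [BMP, §7]. Cass and Lourenço [CL] applied such methods to Schubert varieties. The combinatorics in §5 is that of Postnikov's positroids; see [KLS].

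## 2. Results used

Let $M$ be the local model for an Iwahori contained in $\mathcal G$, and $M_0$ its special fibre.

**(I1) Local models** [PZ, Le, HR, FHLR]. The schemes $M$ and $M_{\mathcal G}$ are normal, Cohen–Macaulay, flat and projective over $O$, with reduced special fibres. There is a projective map $M\to M_{\mathcal G}$ that is an isomorphism on generic fibres. The generic fibre is geometrically integral with rational singularities; let $d$ be its dimension.

Moreover $M_0=\bigcup_{w\in{\rm Adm}(\mu)}X_w$. After translation, the $X_w$ are Schubert varieties in the affine flag variety of a tamely ramified simply connected group over $k((u))$. The maximal elements of ${\rm Adm}(\mu)$ are translations $t_\lambda$ of length $d$, where $\lambda$ runs through one orbit of the finite Weyl group. Put $Z_\lambda=X_{t_\lambda}$.

**(I2) Schubert varieties** [PR1, §§8–9; Mt]. Each $X_w$ is normal and Cohen–Macaulay, and $H^i(X_w,\mathcal O)=0$ for $i>0$. Its open cell is an affine space, whose reduced complement we denote by $\partial X_w$. A finite union of Schubert varieties is Frobenius split compatibly with all its Schubert subvarieties. In particular, scheme-theoretic intersections of such unions are reduced.

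**(I3) Line bundles** [PR1, §§9–10; Mt; Ku]. An integral linear form $\chi$ on the affine coroot lattice defines a line bundle $L_\chi$. It satisfies the Chevalley formula
$$L_\chi|_{X_w}\cong\mathcal O\Big(\sum\langle\chi,\theta^\vee\rangle X_{ws_\theta}\Big),$$
summed over the positive real affine roots $\theta$ with $\ell(ws_\theta)=\ell(w)-1$. If $\rho$ takes the value $1$ on all simple coroots, then $L_\rho$ is ample and $\omega_{X_w}\cong L_\rho^{-1}\otimes\mathcal I_{\partial X_w}$.

**(I4) Shellability** [HSY, Thm. A]. The graded poset ${\rm Adm}(\mu)\sqcup\{\hat1\}$ is dual EL-shellable. We use this only to prove that $M$ is Gorenstein, which was already known for the groups in Theorems B and C.

**(I5) Bhatt's theorems** [Bh, §5; BMP, Props. 3.6 and 6.10]. Let $(R,\mathfrak m)$ be an excellent local domain of residue characteristic $p$ with a dualizing complex. Let $Y$ be an integral projective $R$-scheme, $Y^+$ its absolute integral closure, and $L$ an ample line bundle on $Y$. Then
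$$H^i_{\mathfrak m}\big(R\Gamma(Y^+,L^{-1})\big)=0\qquad(i<\dim Y).$$
If $R$ is a splinter, it is Cohen–Macaulay and pseudo-rational.

If $d=0$, then $R=O$ and Theorem A is elementary. We assume $d\ge1$.

## 3. The Iwahori local model

The first assertion below goes back to Haines [Ha1].

**Lemma 3.1.** *Each $w\in{\rm Adm}(\mu)$ of length $d-1$ lies below exactly two maximal elements $t_\lambda,t_{\lambda'}$. If $w=t_\lambda s_\theta=t_{\lambda'}s_{\theta'}$ with $\theta,\theta'>0$, then $\theta'=-t_{\lambda'}^{-1}\theta$.*

*Proof.* Write $w=t_\lambda s_\theta<t_\lambda$. The wall of $\theta$ separates the base alcove from its image under $t_\lambda^{-1}$, so it is not parallel to $\lambda$. Hence the linear part of $s_\theta$ sends $\lambda$ to some $\lambda'\ne\lambda$.

We have $w=s_\theta t_{\lambda'}$, so $w<t_{\lambda'}$ by comparing lengths. Thus $t_{\lambda'}^{-1}\theta<0$, which gives the formula for $\theta'$.

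Suppose also that $w=t_{\lambda''}s$ for a reflection $s$. Then $t_{\lambda''-\lambda}=s_\theta s$ is a translation perpendicular to the wall of $\theta$. Since $|\lambda''|=|\lambda|$, we get $\lambda''\in\{\lambda,\lambda'\}$. ∎

We call such components $Z_\lambda,Z_{\lambda'}$ *adjacent*. By the lemma and (I2), a component $Z$ of $M_0$ meets the union of the other components scheme-theoretically in $\partial Z$.

**Proposition 3.2.** *We have $\omega_{M_0}\cong L_\rho^{-1}|_{M_0}$. Hence $M$ is Gorenstein and $\omega_{M/O}^{-1}$ is ample.*

*Proof.* Every interval of length two in ${\rm Adm}(\mu)\sqcup\{\hat1\}$ has four elements. This is standard for Bruhat intervals, and it is Lemma 3.1 for intervals ending in $\hat1$. By (I4) and the Danaraj–Klee theorem [BB, Appendix A2.4], the proper part of this poset is a sphere. Its Möbius number is therefore $\pm1$. The Möbius function of the Bruhat order is $(-1)^{\ell(w)-\ell(v)}$, so
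$$\sum_{w\in{\rm Adm}(\mu)}(-1)^{\ell(w)}=\pm1.$$
Building $M_0$ one cell at a time and using (I2) and (I3), we obtain
$$\chi(M_0,L_\rho^{-1})=\sum_w\chi(X_w,L_\rho^{-1}\otimes\mathcal I_{\partial X_w})=\sum_w\chi(X_w,\omega_{X_w})=\sum_w(-1)^{\ell(w)}\ne0.$$

The Frobenius splitting embeds $H^i(M_0,L_\rho^{-1})$ in $H^i(M_0,L_\rho^{-p^e})$. Since $M_0$ is Cohen–Macaulay, the latter group vanishes for $i<d$ and $e\gg0$. Thus $H^d(M_0,L_\rho^{-1})\ne0$, and duality gives a nonzero map $\sigma:L_\rho^{-1}\to\omega_{M_0}$.

At a point of codimension one, $M_0$ is either regular or the union of two regular branches with reduced intersection. In the second case it has embedding dimension two, so it is a hypersurface. Hence the complement of the Gorenstein locus $U\subset M_0$ has codimension at least two.

For a component $Z$, we have on $Z\cap U$
$$\omega_Z=\mathcal Hom(\mathcal O_Z,\omega_{M_0})=\omega_{M_0}|_Z\otimes\mathcal I_{\partial Z}.$$
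By (I3), $\omega_{M_0}\otimes L_\rho$ is trivial on $Z\cap U$. As $Z$ is normal and projective, $\sigma|_{Z\cap U}$ is a constant. If this constant is nonzero, so are those of the adjacent components.

A connected Cohen–Macaulay scheme is connected in codimension one. So $\sigma$ is an isomorphism on $U$. Both sheaves satisfy $S_2$, so it is an isomorphism everywhere. ∎

For tamely ramified groups, the next statement follows from the divisor theorem of [PR2]. We give a direct proof that also covers wild Weil restrictions.

**Proposition 3.3.** *There is a Cartier divisor $D=\sum c_\lambda Z_\lambda$ on $M$ such that $c_\lambda\ne c_{\lambda'}$ for all adjacent $Z_\lambda,Z_{\lambda'}$.*

*Proof.* Choose $\chi$ of level zero, that is, vanishing on the canonical central elements. We may arrange that $\langle\chi,\theta^\vee\rangle\ne0$ for the finitely many $\theta$ in Lemma 3.1.

Translations fix $\chi$, so that lemma gives $\langle\chi,\theta^\vee\rangle+\langle\chi,\theta'^\vee\rangle=0$. Summing the Chevalley formula over all components yields
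$$c_1(L_\chi)\cap[M_0]=0.$$

By (I2) and Mayer–Vietoris, $H^i(M_0,\mathcal O)=0$ for $i>0$. Deformation theory and Grothendieck's existence theorem therefore lift $L_\chi|_{M_0}$ to a line bundle $\mathcal L$ on $M$.

Let $H$ be ample on $M$. Intersection numbers are constant in flat families. So on the generic fibre $\mathcal L\cdot H^{d-1}=0$, and also $\mathcal L^2\cdot H^{d-2}=0$ if $d\ge2$. By the Hodge index theorem, $\mathcal L$ is numerically trivial on the generic fibre. It is torsion there, since $H^1(\mathcal O)=0$ by semicontinuity. After replacing $\chi$ by a multiple, $\mathcal L=\mathcal O(D)$ with $D=\sum c_\lambda Z_\lambda$.

The divisor $(D-c_\lambda M_0)|_{Z_\lambda}$ is supported on $\partial Z_\lambda$ and represents $L_\chi|_{Z_\lambda}$. Such a representative is unique, because units on the open cell are constant. So its multiplicity along a boundary divisor $X_w\subset Z_\lambda\cap Z_{\lambda'}$ is $\langle\chi,\theta^\vee\rangle\ne0$. If $c_\lambda=c_{\lambda'}$, this multiplicity would be zero, since no third component contains $X_w$. ∎

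## 4. Proof of Theorem A

### Proof of (1)

**Step 1: choice of a component.** Put $Y=M\times_{M_{\mathcal G}}\operatorname{Spec}R$. By excellence, $Y\to M$ is a regular morphism. Thus $Y$ is normal and Gorenstein, and $Y_0=\operatorname{div}(\varpi)$ is reduced. The map $Y\to\operatorname{Spec}R$ is projective and is an isomorphism after inverting $\varpi$. Hence $Y$ is integral of dimension $d+1$, and $H^0(Y,\mathcal O_Y)=R$. Its dualizing sheaf $\omega$ is the pullback of $\omega_{M/O}$, so $\omega^{-1}$ is ample.

Pull $D$ back to $Y$. Choose a component $Z$ of $Y_0$ on which its coefficient $c$ is smallest, and put $\Delta=D-cY_0$. The scheme $Z$ is a connected component of the normal preimage of some $Z_\lambda$. Let $\partial\subset Z$ be the preimage of $\partial Z_\lambda$, and let $Z'$ be the union of the other components of $Y_0$. Then:

- $Z\cap Z'=\partial$ as schemes.
- $\Delta$ is an effective Cartier divisor supported on $Z'$. By Proposition 3.3 and the minimality of $c$, we have $\Delta|_Z\ge\partial$.
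- $Z\setminus\partial$ is regular and affine, because the open cell is and $Y\to M$ is regular and affine.
- $Z$ has a Frobenius splitting $\varphi$ with $\varphi(\mathcal I_\partial)\subset\mathcal I_\partial$. It is pulled back from $Z_\lambda$, since Frobenius pushforward commutes with completion for $F$-finite rings.

Let $\mathcal O^+$ be the direct image of $\mathcal O_{Y^+}$ on $Y$. Let $\mathcal P\subset\mathcal O^+$ be the ideal of an integral closed subscheme $Z^+\subset Y^+$ dominating $Z$. Put $\delta=1-t$. Choose an integer $m$ so large that
$$\omega^{-m}(\Delta)\ \text{is ample}\qquad\text{and}\qquad 2\Delta\le m\delta\,Y_0.$$

Let $\mathcal J\subset\mathcal O^+$ be the invertible ideal locally generated by an $m$-th root of an equation of $\Delta$. Since $\Delta\le mZ'$, we have $\mathcal I_{Z'}\subset\mathcal J$. The element $\varpi^{\delta/2}$ lies in both $\mathcal P$ and $\mathcal J$, so
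$$\varpi\mathcal O_Y\subset\varpi^\delta\mathcal O^+\subset\mathcal P\mathcal J.\tag{4.1}$$
We obtain a map of exact sequences
$$\begin{array}{ccccccccc}
0&\to&\varpi\mathcal O_Y&\to&\mathcal I_{Z'}&\to&\mathcal I_\partial&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&\mathcal P\mathcal J&\to&\mathcal J&\to&\mathcal J/\mathcal P\mathcal J&\to&0.
\end{array}\tag{4.2}$$

**Step 2: the right arrow is a filtered colimit of split injections.** Since $Z\not\subset\Delta$, we can identify $\mathcal J/\mathcal P\mathcal J$ with an ideal of $\mathcal O_{Z^+}$. Let $g:W\to Z$ be the normalization in a finite subextension of $K(Z^+)/K(Z)$. Let $\mathcal J_W$ be the intersection of this ideal with $K(W)$. Its local sections $s$ satisfy $m\operatorname{div}(s)\ge g^*\partial$. We construct a retraction of $\mathcal I_\partial\subset\mathcal J_W$.

Finite extensions of regular rings of characteristic $p$ split, by Hochster's theorem. Applying this to $Z\setminus\partial$ gives a $K(Z)$-linear map $\psi:K(W)\to K(Z)$ and an integer $a\ge0$ with
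$$\psi(1)=1,\qquad\psi(g_*\mathcal O_W)\subset\mathcal O_Z(a\partial).$$
Take $q=p^e\ge m(a+1)$. For $s\in\mathcal J_W$ we have $\operatorname{div}(s^q)\ge(a+1)g^*\partial$. Checking in codimension one gives $\psi(s^q)\in\mathcal I_\partial$. The map
$$s\longmapsto\varphi^e(\psi(s^q))$$
is $\mathcal O_Z$-linear, takes values in $\mathcal I_\partial$, and is the identity on $\mathcal I_\partial$.

**Step 3: local cohomology.** For quasi-coherent $\mathcal F$ on $Y$, write
$$\mathsf H^i(\mathcal F)=H^i_{\mathfrak m}\big(R\Gamma(Y,\omega\otimes\mathcal F)\big).$$
This functor commutes with filtered colimits. For coherent $\mathcal F$, Grothendieck duality and local duality identify its Matlis dual with $\operatorname{Ext}_Y^{d+1-i}(\mathcal F,\mathcal O_Y)$.

In particular, $\mathsf H^{d+1}(\varpi\mathcal O_Y)$ is the injective hull of $k$ over $R$. Also $\mathsf H^d(\mathcal I_\partial)\ne0$. Indeed, the top row of (4.2) does not split, because $\mathcal I_{Z'}$ is torsion-free on $Y$ while $\mathcal I_\partial$ is a nonzero torsion sheaf.

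The line bundle $\omega\otimes\mathcal J$ descends to a finite normal cover of $Y$, where its inverse is ample. So $\mathsf H^d(\mathcal J)=0$ by (I5). Together with Step 2, this shows that
$$\mathsf H^d(\mathcal I_\partial)\to\mathsf H^d(\mathcal J/\mathcal P\mathcal J)\to\mathsf H^{d+1}(\mathcal P\mathcal J)$$
is injective. By (4.2), this composite factors through $\mathsf H^{d+1}(\varpi\mathcal O_Y)$. Hence
$$\mathsf H^{d+1}(\varpi\mathcal O_Y)\to\mathsf H^{d+1}(\mathcal P\mathcal J)$$
is injective on a nonzero submodule. Any two nonzero submodules of the injective hull of $k$ meet, so this map is injective. By (4.1), multiplication by $\varpi^t$ induces an injection $\mathsf H^{d+1}(\mathcal O_Y)\to\mathsf H^{d+1}(\mathcal O^+)$.

**Step 4: duality.** Let $\pi:Y'\to Y$ be the normalization in $\operatorname{Frac}S$. By Step 3, the map $\varpi^t:\mathcal O_Y\to\pi_*\mathcal O_{Y'}$ is injective on $\mathsf H^{d+1}$. Dually, evaluation at $\varpi^t$ is a surjection
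$$\operatorname{Hom}(\pi_*\mathcal O_{Y'},\mathcal O_Y)\to R.$$
Take a preimage of $1$, pass to global sections, and restrict to $S\subset H^0(Y',\mathcal O_{Y'})$. ∎

### Proof of (2) and (3)

We use the trace argument familiar from Schwede and Tucker's work on finite covers in characteristic $p$. Let $\mathfrak D^{-1}\subset\operatorname{Frac}R'$ be the trace dual of $R'$ over $R$. At a height one prime over $\varpi$ with ramification index $e$, the element $\varpi$ has order $e$ and the different has order $e-1$. At the other height one primes the different is trivial. Hence
$$\mathfrak D^{-1}=\varpi^{-1}\sqrt{\varpi R'}.\tag{4.3}$$

Choose a rational $t\in[0,1)$ with $te\ge e-1$ for all these $e$. Let $S\supset R'$ be a finite extension domain. We may enlarge $S$ so that it is normal and contains $\varpi^t$. Then $\varpi^t\mathfrak D^{-1}\subset S$.

Take $\phi:S\to R$ as in (1). Define the $\operatorname{Frac}R'$-linear map $\psi:\operatorname{Frac}S\to\operatorname{Frac}R'$ by
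$$\operatorname{Tr}(\psi(s))=\phi(\varpi^ts).$$
For $s\in S$ and $a\in\mathfrak D^{-1}$ we have $\operatorname{Tr}(a\psi(s))=\phi(\varpi^tas)\in R$. Since $R'$ is a reflexive $R$-module, it follows that $\psi(S)\subset R'$.

The ring $R$ is normal and henselian, so $R'$ is local and the trace sends its maximal ideal into $\mathfrak m$. As $\operatorname{Tr}\psi(1)=1$, the element $\psi(1)$ is a unit. Thus $R'\subset S$ splits, and (I5) gives (2).

In the Iwahori case $R$ is Gorenstein by Proposition 3.2, so $\omega_{R'}\cong\mathfrak D^{-1}$. Now (3) follows from (2) and (4.3). ∎

*Proof of the Corollary.* Normalization commutes with completion for excellent schemes, and Galois extensions of degree prime to $p$ are tame. So in both (a) and (b), the completed local rings at closed points of the special fibre are splinters. This property descends along faithfully flat maps and passes to localizations. Apply (I5) at the points of the special fibre. The generic fibres have rational singularities. ∎

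## 5. Proof of Theorem B

### Local equations

The Iwahori local model parametrizes rank $r$ subbundles $F_i\subset\mathcal O^h$, for $i\in\mathbb Z/h$, with $\varphi_i(F_{i-1})\subset F_i$. Here $\varphi_i$ multiplies the $i$-th coordinate by $p$. In the Siegel case one also requires $F_{-i}=F_i^\perp$. These schemes are flat [Gö] and coincide with $M$.

Let $\beta_i$ and $\alpha_i$ be the determinants of $\varphi_i$ on the subbundles and on the quotients, normalized so that $\alpha_i\beta_i=p$. Let $R$ be the completed local ring at $x$. By [Ma, §§2, 3.1, 3.3], the two models become over $R$ the spectra of
$$C^{GL}=\frac{R[u_1,\dots,u_n]}{(u_i^N-\alpha_i)},\qquad C^{HS}=\frac{R[u_1,v_1,\dots,u_n,v_n]}{(u_i^N-\alpha_i,\ v_i^N-\beta_i,\ u_iv_i-u_1v_1)}.$$
Every unit of $R$ is an $N$-th power. So neither the trivializations nor the unit in the Oort–Tate constant affect these algebras.

### Necklaces

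The stratum $T$ is the orbit of the point $F_i=\langle e_a:a\in T_i\rangle$. The rank criterion for the Bruhat order ([BB, Thm. 8.3.7], and [KR] for the symplectic case) says that $T$ lies in the closure of $T'$ if and only if
$$|T'_i\cap(i,j]|\le|T_i\cap(i,j]|\qquad(i\le j\le i+h).$$
In this case we call $T'$ a *generization* of $T$.

The components $Z_I$ of $M_0$ correspond to the constant necklaces $I$, with $I=I^\perp$ in the Siegel case. Along $Z_I$, the function $\beta_i$ has order $1$ if $i\in I$ and order $0$ otherwise. The component $Z_I$ contains the stratum $T$ exactly when $I$ belongs to
$$\mathcal B(T)=\{I:\ |I|=r,\ \ |I\cap(i,j]|\le|T_i\cap(i,j]|\ \text{ for all } i\le j\le i+h\}.$$
We allow $I\neq I^\perp$ in this definition, even in the Siegel case.

A *height function* of $I$ is a map $y:\mathbb Z\to\mathbb Z$ with $y(a)-y(a-1)=\mathbf 1_I(a)$. Let $y_i$ be the height function of $T_i$ with $y_i(i)=0$. The height functions of members of $\mathcal B(T)$ are exactly the integer *solutions* of
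$$y(a+h)=y(a)+r,\qquad y(j)-y(i)\le y_i(j)\quad(i,j\in\mathbb Z).$$
Indeed, these inequalities force all increments to be $0$ or $1$. Solutions are closed under pointwise minimum and maximum.

In the Siegel case put $y^\perp(a)=y(-a)+a$. This is a height function of $I^\perp$. We have $y_{-i}^\perp=y_i+i$, so $\perp$ preserves solutions. We call $I$ or $y$ *self-dual* if it is fixed by $\perp$.

**Lemma 5.1.**

(a) *Every $T_l$ lies in $\mathcal B(T)$. Hence $T'$ is a generization of $T$ if and only if all $T'_i$ lie in $\mathcal B(T)$.*

(b) *We have $y_i(j)+y_j(i)=|T_i\setminus T_j|$. Hence, if $T_i=T_j$, every solution satisfies $y(j)-y(i)=y_i(j)$.*

(c) *Fix $0\le i\le n$ and let $C=\{j\in\mathbb Z:T_j=T_i\}$. There are two solutions, self-dual in the Siegel case, whose difference on $\{0,\dots,n\}$ is $\mathbf 1_C$.*

*Proof.* For $i\le j\le i+h$, iterating the necklace condition gives
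$$T_i\setminus T_j\subset(i,j],\qquad T_j\cap(i,j]\subset T_i.\tag{5.1}$$
If $i\le l\le j$, then $T_i\setminus(i,j]\subset T_l$. If $j\le l\le i+h$, then $T_l\cap(i,j]\subset T_i$. In both cases $|T_l\cap(i,j]|\le|T_i\cap(i,j]|$, which proves (a).

For (b), periodicity reduces us to $i\le j\le i+h$. The sum is then $|T_i\cap(i,j]|-|T_j\cap(i,j]|$, and (5.1) applies.

For (c), take $j\in C$ and $l\notin C$. By (b),
$$y_i(j)-y_i(l)=-y_j(l)\le y_l(j)-1.$$
So $y_i$ and $y_i+\mathbf 1_C$ are both solutions. This settles the unitary case.

In the Siegel case, consider the self-dual solutions
$$y=\min(y_i,\ y_i^\perp),\qquad y'=\min(y_i+\mathbf 1_C,\ y_i^\perp+\mathbf 1_{-C}).$$
If $T_i$ is self-dual, then $C=-C$ and $y'-y=\mathbf 1_C$. Otherwise $C\cap(-C)=\emptyset$, and for $j\in C$ part (b) gives
$$y_i^\perp(j)-y_i(j)=y_j(-j)+j=\tfrac12|T_j\setminus T_{-j}|>0.$$
Thus $y'-y=\mathbf 1_{C\cup(-C)}$.

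It remains to show that $T_{-j}=T_i$, with $0\le i,j\le n$, implies $T_j=T_i$. By duality $T_{-i}=T_j$, so we may assume $i\le j$. By (5.1), the set $T_i\setminus T_j=T_{-j}\setminus T_{-i}$ lies in both $(i,j]$ and $(-j,-i]$. These intervals are disjoint modulo $2n$. ∎

### Kummer theory

Put $\gamma_j=\alpha_1\cdots\alpha_j$ and $\gamma_0=1$. Along a component with height function $y$, the order of $\gamma_j$ is $j-y(j)+y(0)$. Since $R$ is normal, Lemma 5.1(b) gives
$$\gamma_j/\gamma_i\in p^{|(i,j]\setminus T_i|}R^\times\qquad\text{if } i<j\text{ and }T_i=T_j.\tag{5.2}$$

Write a Laurent monomial in $p,\alpha_1,\dots,\alpha_n$ as $p^c\prod_{j=0}^n\gamma_j^{m_j}$ with $\sum m_j=0$. We claim that it is an $N$-th power in $\operatorname{Frac}R$ if and only if both of the following hold:

- (i) for each $0\le i\le n$, the sum of the $m_j$ with $T_j=T_i$ is divisible by $N$;
- (ii) its order along one fixed component through $x$ is divisible by $N$.

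Condition (ii) is clearly necessary. Condition (i) follows by comparing the orders along the two components supplied by Lemma 5.1(c). Conversely, (i) and (5.2) show that the monomial is a power of $p$ times an $N$-th power. Condition (ii) then makes the exponent of $p$ divisible by $N$.

Modulo $N$, there are $N^{n+1-\nu(T)}$ vectors $(m_j)$ satisfying (i). Since $R$ is henselian, the points of the normalization over $x$ correspond to the field factors of $C^{HS}\otimes\operatorname{Frac}R$, respectively $C^{GL}\otimes\operatorname{Frac}R$.

*Siegel case.* The algebra is obtained by adjoining $N$-th roots of $p,\alpha_1,\dots,\alpha_n$. Condition (ii) determines $c$ modulo $N$. By Kummer theory there are $N^{n+1-\nu(T)}$ factors.

*Unitary case.* Only monomials with $c=0$ occur. By (5.2), the order in (ii) maps the group of vectors satisfying (i) onto $g(T)\mathbb Z/N\mathbb Z$. Its kernel has $g(T)N^{n-\nu(T)}$ elements, and this is the number of factors. By Kummer theory, the same computation shows that $p$ is an $N$-th power in a factor if and only if $g(T)=1$.

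In both cases Theorem A(2) applies to each completed local ring $R'$ of the normalization. As in the Corollary, the normalization is Cohen–Macaulay and pseudo-rational.

Every ramification index over $p$ equals $N$. Indeed, tame inertia is cyclic of exponent dividing $N$, and along each component some $\alpha_i$ has order one. Hence $\sqrt{pR'}$ is principal if and only if $p$ is an $N$-th power in $R'$. Theorem A(3) now gives both Gorenstein statements. ∎

## 6. Proof of Theorem C

### Branches

At $x$, the function $\beta_i$ is a unit if and only if $i\notin T_{i-1}$, and $\alpha_i$ is a unit if and only if $i\in T_i$. So one of them is a unit exactly when $T_{i-1}=T_i$. It follows that $\mathcal A^{HS}$ has $N^{f(T)}$ points over $x$.

The group $\mu_N^{n+1}$ acts on $\mathcal A^{HS}$ by
$$(u_i,v_i)\mapsto(\zeta_iu_i,\ \zeta_0\zeta_i^{-1}v_i),$$
and it permutes these points transitively. By Theorem B, each point has $N^{n+1-\nu(T)-f(T)}$ preimages in the normalization.

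### Condition (6) implies (1)–(5)

Assume that all $T_i$ are self-dual. Put $\Sigma=\{1\le i\le n:T_{i-1}\ne T_i\}$ and $m=|\Sigma|$. For $i\in\Sigma$, the set $T_i$ is obtained from $T_{i-1}$ by replacing $i$ with $i^*$. Such necklaces therefore correspond bijectively to pairs $(T_0,\Sigma)$ with $T_0$ self-dual and $\Sigma\subset T_0\cap(0,n]$. There are $3^n$ such pairs.

For $0\le l\le n$, define a necklace by $T^{(l)}_{\pm i}=T_{\min(i,l)}$ for $0\le i\le n$. By Lemma 5.1(a), these necklaces form a chain of generizations of $T$ with $m$ strict steps. So the stratum $T$ has dimension at most $d-m$.

Consider the closed subscheme $V\subset M$ defined by $p$ and by all $\alpha_i,\beta_i$ with $i\in\Sigma$. Each of these equations defines a Cartier divisor with multiplicities at most one on the normal scheme $M$. Each therefore defines a reduced union of Schubert varieties. By (I2), so is $V$.

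We claim that near $x$ the scheme $V$ equals the stratum $T$. Since $T_i=T_{-i}$, Lemma 5.1(b) shows that every solution satisfies $y(i)-y(-i)=i$. Thus every $I\in\mathcal B(T)$ is self-dual. The same lemma shows that $I$ agrees with $T_0$ on $(0,n]\setminus\Sigma$.

Consequently any generization $T'$ satisfies (6), has $\Sigma'\subset\Sigma$, and has $T'_0$ agreeing with $T_0$ on $(0,n]\setminus\Sigma$. If its stratum lies in $V$, then $\Sigma'=\Sigma$. This forces $T'_0=T_0$, so $T'=T$, proving the claim.

Strata are smooth. Hence the maximal ideal of $R$ is generated by $p$, the $\alpha_i,\beta_i$ with $i\in\Sigma$, and $d-m$ further elements. We get a surjection
$$O[[s_1,\dots,s_{d-m},\ a_i,b_i\ (i\in\Sigma)]]/(a_ib_i-p)\longrightarrow R.$$
The source is a normal domain of dimension $d+1$, so this is an isomorphism.

Put $\pi=u_1v_1$, so that $\pi^N=p$. For $i\notin\Sigma$, one of $u_i,v_i$ is an $N$-th root of a unit, and it determines the other through $u_iv_i=\pi$. Each local factor of $C^{HS}$ is therefore
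$$O[\pi][[s_1,\dots,s_{d-m},\ u_i,v_i\ (i\in\Sigma)]]/(u_iv_i-\pi).$$
This ring is a flat complete intersection over $O[\pi]$, with reduced special fibre and regular generic fibre. So it is normal, and (1)–(5) hold.

### If (6) fails, then (1)–(5) fail

We first find a simple generization of $T$. The sets $T_0$ and $T_n$ are always self-dual. Let $a$ be the least index in $\{1,\dots,n-1\}$ with $T_a$ not self-dual. Then
$$T_a=(T_{a-1}\setminus\{a\})\cup\{c\}\qquad\text{with } c\notin T_{a-1},\ c\ne a^*.$$
So $T_a$ contains both $c$ and $c^*$, neither $a$ nor $a^*$, and one element of every other dual pair.

Since $c\in T_a\setminus T_{-a}$, (5.1) gives $c\notin(-a,a]$. Hence the element $b$ of $\{c,c^*\}\cap(0,n]$ satisfies $a<b\le n$.

Let $y$ be a height function of $T_a$. On one period, $\max(y,y^\perp)=y+\mathbf 1_{\{a,\dots,b-1\}}$. Hence the self-dual set $J=(T_a\setminus\{b\})\cup\{a\}$ lies in $\mathcal B(T)$. Define
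$$T'_i=T_a,\quad T'_{-i}=T_a^\perp\quad(a\le i<b),\qquad T'_i=J\quad\text{for all other }i.$$
This is a Siegel necklace. By Lemma 5.1(a), it is a generization of $T$.

We have $\nu(T')=2$ and $f(T')=n-2$. So every point over $T'$ has $N\ge2$ branches, and the flat closure is not normal there.

The model is also not flat at these points. The torsion element below is a variant of the one in [Ma]. At a point of the stratum $T'$, apply (5.2) to the pair $(a-1,b)$ and to the pairs $(i-1,i)$ with $a<i<b$. This gives $\alpha_a\alpha_b\in pR^\times$. After rescaling, we may assume $\alpha_b=\beta_a$ and $\beta_b=\alpha_a$. Put
$$\xi=u_au_b^{N-1}-v_bv_a^{N-1}\in C^{HS}.$$
Then $u_b\xi=u_a\alpha_b-u_av_a^N=0$. Since $u_b$ divides $p$, we get $p\xi=0$.

Each local factor of $C^{HS}$ maps onto $k[u_a,u_b]/(u_a^N,u_b^N)$: kill $\mathfrak m$, $v_a$ and $v_b$, and evaluate the variables with other indices at the chosen point. The image of $\xi$ is $u_au_b^{N-1}$, which is nonzero because $N\ge2$. So no local factor is flat.

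The non-flat locus of $\mathcal A^{HS}$ and the non-normal locus of its flat closure are closed and stable under $\mu_N^{n+1}$. Each is therefore the full preimage of a closed subset of the Iwahori model. This subset contains the stratum $T'$, hence also the stratum $T$. Thus (1) and (4) fail at $z$. By topological flatness the $p$-torsion is nilpotent, so (2) fails as well.

Finally, both schemes are normal on the generic fibre and over the constant necklaces. So both are regular in codimension one, as Haines and Stroh had shown. By Serre's criterion, (3) implies (2) and (5) implies (4). This proves the equivalence.

For $n\ge2$, the minimal necklace has $T_1=\{2,\dots,n+1\}$, which contains both $n$ and $n^*$. So it violates (6). All Kottwitz–Rapoport strata of the Siegel model are nonempty [Ha2, §13], including the stratum $T'$ constructed above. This proves the last assertion. ∎
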